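# The final state of the transverse instability of the KP-I line soliton

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time fate of an unstable line soliton of the KP-I equation on the cylinder, for every speed and every small perturbation in the energy space. For all large times the solution is close to a sum of explicit solitary waves with distinct speeds. For an open dense set of small perturbations the outcome is always the same: a line soliton of speed $4z$ breaks into $\lceil z\rceil-1$ Zaitsev waves and one stable line soliton. The proof rests on a sharp lower bound for the $L^2$ norm of a time-periodic Schrödinger potential, with a description of its optimizers.

## 1. Introduction

We study the KP-I equation
$$u_t+6uu_x+u_{xxx}=3\partial_x^{-1}u_{yy},\qquad (x,y)\in\mathbb R\times\mathbb T,\quad \mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1.1}$$
The energy space $E$ consists of the real functions with $u$, $u_x$ and $v:=\partial_x^{-1}u_y$ in $L^2$. By a *solution* we mean a distributional solution $u\in C(\mathbb R;E)$ that conserves the mass $\|u\|_2^2$ and the energy $\mathcal E(u)=\int (u_x^2+3v^2-2u^3)$. Robert [15] proved that (1.1) is globally well-posed in $E$, with solutions of this kind.

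Fix $z>0$ and put
$$N=\lceil z\rceil,\qquad \kappa_j=\sqrt{z-j}\quad(j\in\mathbb Z,\ j<N),\qquad \kappa_N=0 .$$
For integers $p<q\le N$ let
$$Z_{pq}=2\partial_x^2\log\Big(\cosh\big((\kappa_p-\kappa_q)x\big)+\frac{2\sqrt{\kappa_p\kappa_q}}{\kappa_p+\kappa_q}\cos\big((q-p)y\big)\Big),\qquad c_{pq}=4(\kappa_p^2+\kappa_p\kappa_q+\kappa_q^2).$$
Then $Z_{pq}(x-c_{pq}t,y)$ solves (1.1). For $q<N$ it is a Zaitsev wave [20], a periodic chain of lumps. For $q=N$ it is the line soliton $2\kappa_p^2\operatorname{sech}^2(\kappa_px)$. In particular, $Z_{0N}$ is the line soliton of speed $4z$.

### Previous results

The transverse instability was discovered by Kadomtsev and Petviashvili [4], and Zakharov [21] computed the unstable modes. Rousset and Tzvetkov [16] proved that $Z_{0N}$ is orbitally stable for $z<1$ and unstable for $z>1$. Yamazaki [17] proved stability for $z=1$ and for the nearby Zaitsev waves. Liu and Wei [9] proved nondegeneracy of the Zaitsev waves on their minimal period and followed their Morse index along the family.

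What happens after the instability sets in has been studied through special exact solutions [8, 11, 14], formal asymptotics [1] and numerics [3, 7]. For the Zakharov–Kuznetsov equation, Pelinovsky [13] derived a normal form for nearly critical speeds, and noted that his method does not apply to KP-I. For the same equation, Yamazaki proved asymptotic stability up to the critical speed [18] and constructed center-stable manifolds [19].

These theorems follow a solution only while it stays near the line soliton. To our knowledge, the later behaviour of general perturbations of a line soliton of fixed supercritical speed was not known for either equation.

### New results

**Theorem 1.** *Let $z>0$, $1\le n\le N$ and $Z=Z_{0n}$. There are a ball $\mathcal U\subset E$ centered at $Z$ and a real-analytic function $\Delta:\mathcal U\to\mathbb C$, not identically zero, with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that every solution with $\|u(0)-Z\|_E<\delta$ satisfies (a)–(c).*

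*(a) (Resolution.) There are integers $0=n_0<\dots<n_m=n$ and functions $x_i(t),y_i(t)$ such that, for all sufficiently large $t$,*
$$\Big\|u(t)-\sum_{i=1}^m Z_{n_{i-1}n_i}\big(x-x_i(t),y-y_i(t)\big)\Big\|_E\le\varepsilon. \tag{1.2}$$
*Moreover, $\limsup_{t\to\infty}|x_i(t)/t-c_{n_{i-1}n_i}|\le\varepsilon$.*

*(b) (Generic complete break-up.) If $\Delta(u(0))\neq0$, then (a) holds with $m=n$. The waves are $Z_{01},Z_{12},\dots,Z_{n-1,n}$.*

*(c) (All times.) For every $t\in\mathbb R$, $u(t)$ is within $\varepsilon$ in $E$ of a sum of at most $n$ of the explicit Gram potentials of Section 3. If $n=1$, it is within $\varepsilon$ of a translate of $Z$.*

The line soliton is the case $n=N$. The set $\{\Delta\ne0\}$ is open and dense in $\mathcal U$. So a line soliton generically ends as $N-1$ Zaitsev waves followed by a line soliton of speed $4(z-N+1)\in(0,4]$.

By (c), with $z-j$ in place of $z$, each of these final waves $Z_{j,j+1}$ is orbitally stable. The cases $2\le n<N$ show that Zaitsev waves of period $2\pi/n$ are unstable, and give their fate. Genericity is needed in (b), because by Lemma 3.1 each of the $2^{n-1}$ outcomes in (a) occurs arbitrarily close to $Z$. We do not claim that the remainder in (1.2) disperses, and we give no rate for $\delta(\varepsilon)$.

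The main tool concerns the Lax operator
$$H_u=\mathrm i\partial_y+\partial_x^2+u .$$
For $j<N$ define $a_j\in(\kappa_{j+1},\kappa_j)$ by $2a_j^2=\kappa_j^2+\kappa_{j+1}^2$, and put
$$K_j(u)=\{\psi:\ e^{a_jx}\psi\in L^2,\ H_u\psi=z\psi\},\qquad J(u)=\{j<N:\ K_j(u)\ne0\},$$
$$\mu(J)=\frac{32\pi}{3}\sum_{j\in J}(\kappa_j^3-\kappa_{j+1}^3).$$
We write $[p,q)$ for $\{p,\dots,q-1\}$.

**Theorem 2.** *Every $u\in E$ satisfies*
$$\|u\|_2^2\ge\mu(J(u)).$$
*Call $u\ne0$ extremal if equality holds. Each $Z_{pq}$ is extremal, with $J(Z_{pq})=[p,q)$. Every extremal is a Gram potential whose blocks partition $J(u)$, and it has $\dim K_j(u)=1$ for $j\in J(u)$.*

The wave $Z_{0n}$ has one bound state, which is an eigenfunction in $n$ different weighted spaces. Under perturbation this gives $n$ conserved eigenvalues. Theorem 2 and conservation of mass then trap the solution near sums of extremals (Section 5). The positions of the $n$ eigenfunctions show how the solution splits (Section 6). Two eigenfunctions with different eigenvalues cannot travel together forever (Section 7).

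The use of exponential weights goes back to Pego and Weinstein [12]. Combining eigenvalue constraints with concentration compactness follows the strategy of Killip and Vişan [6] for KdV. The binary Darboux transformation is classical [10].

## 2. The Lax operator

Write $\langle f,g\rangle=\int f\bar g$ and $S_s=[s,s+1]\times\mathbb T$. The notation $f(\cdot-s)$ means translation in $x$.

Let $(\xi,k)$ be the Fourier variables and $\Lambda=1+|\xi|+|k+\xi^2|$. Let $G,X,Y,W$ be the $L^2$-based spaces with Fourier weights
$$1+|\xi|,\qquad \Lambda,\qquad (1+|\xi|)\Lambda,\qquad 1+\xi^2+|k|,$$
respectively. Then $Y\subset W\subset C_0$, and $W$ is an algebra. We have $\Lambda^{-1}\in L^r$ for all $r>2$. By Hausdorff–Young, $X\subset L^r$ for $2\le r<\infty$, and the embedding is locally compact.

For a weight $\omega(x)$ put $\|f\|_{X_\omega}=\|\omega f\|_X$, and write $X_a$ when $\omega=e^{ax}$. We use the same notation for the other spaces.

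The space $E$ embeds in the space with Fourier weight $(1+\xi^2+|k|)^{1/2}$. That norm localizes in $x$ and controls $L^r$ for $2\le r<6$. Hence
$$\sum_{s\in\mathbb Z}[u]_s^2\le C\|u\|_E^2,\qquad [u]_s:=\|u\|_{L^4(S_s)}+\|u_x\|_{L^2(S_s)} .\tag{2.1}$$
Also $\|u\|_3^3\le \|u\|_2^{4/3}\|u\|_5^{5/3}$, so mass and energy bound the $E$ norm. Multiplication by $u$ maps $X\to L^2$ and $Y\to G$ with norm at most $C(\|u\|_4+\|u_x\|_2)$. Approximating $u$ by test functions shows that both maps are compact.

Call $a>0$ *admissible* if it is not one of the $\kappa_j$. The symbol of $e^{ax}(H_0-z)e^{-ax}$ is
$$a^2-z-k-\xi^2-2\mathrm ia\xi,\tag{2.2}$$
and for admissible $a$ its modulus is comparable to $\Lambda$. So for $\lambda\in\mathbb C$ near $z$, the operator $H_u-\lambda$ is Fredholm of index zero from $X_{\pm a}$ to $L^2_{\pm a}$ and from $Y_{\pm a}$ to $G_{\pm a}$. It is invertible when $u=0$.

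Distributional solutions of $H_u\psi=\lambda\psi$ in $L^2_a$ annihilate the range of $H_u-\bar\lambda$ on $Y_{-a}$, and vice versa. Counting dimensions shows that all such solutions lie in $Y_a$, and that the two kernels have equal dimension.

**Lemma 2.1.** *Let $a<a'$ be admissible and $\omega=(e^{-ax}+e^{-a'x})^{-1}$. Let $V$ be the span of the functions $e^{-\kappa_jx-\mathrm ijy}$ with $a<\kappa_j<a'$. For $f$ in $X_\omega$ or $Y_\omega$, respectively,*
$$\operatorname{dist}_{X_\omega}(f,V)\le C\|(H_0-z)f\|_{L^2_\omega},\qquad \operatorname{dist}_{Y_\omega}(f,V)\le C\|(H_0-z)f\|_{G_\omega}.$$

*Proof.* Split $g=(H_0-z)f$ as $\omega e^{-ax}g+\omega e^{-a'x}g$. Invert $H_0-z$ on the first term in the weight $e^{ax}$ and on the second in the weight $e^{a'x}$. Both weights dominate $\omega$. Subtracting the two results from $f$ leaves a solution of $H_0h=zh$ in $L^2_\omega$. Expanding in Fourier series in $y$ shows that $h\in V$. ∎

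Let $B=-4\partial_x^3-6u\partial_x-3u_x+3\mathrm iv$. This operator is formally skew-adjoint, and $[B,H_u]=-u_{xxx}-6uu_x+3v_y$.

**Lemma 2.2 (isospectrality).** *Let $u$ be a solution, $a$ admissible and $\lambda$ near $z$. The dimension of $\ker(H_{u(t)}-\lambda)$ in $X_a$ is independent of $t$. Each nonzero element of the kernel at $t=0$ extends to a continuous family $\psi(t)\in Y_a$ of nonzero kernel elements with $\psi_t=B\psi$ in distributions.*

*Proof.* By (1.1), $u\in C^1(\mathbb R;W^*)$. For $\psi\in Y_a$ and $\phi\in Y_{-a}$,
$$\langle u_t\psi,\phi\rangle=-\langle (H_u-\lambda)\psi,B\phi\rangle-\langle B\psi,(H_u-\bar\lambda)\phi\rangle .\tag{2.3}$$
For test functions this is the commutator identity. It extends by density, because $\psi\bar\phi\in W$ and $B$ maps $Y_{\pm a}$ to $(G_{\mp a})^*$.

Let $d$ be the dimension at a time $t_0$. Choose test functions $h_1,\dots,h_d$ that pair nondegenerately with the kernel, and $g_1,\dots,g_d$ that do so with the adjoint kernel. Consider the bordered systems
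$$(H_{u(t)}-\lambda)\psi_l=\sum_kD_{lk}g_k,\qquad\langle\psi_l,h_k\rangle=\delta_{lk},$$
$$(H_{u(s)}-\bar\lambda)\phi=f+\sum_k\gamma_kh_k,\qquad \langle g_k,\phi\rangle=\beta_k ,$$
where a test function $f$ and $\beta\in\mathbb C^d$ are given. For $t,s$ near $t_0$ they have unique solutions $(\psi_l,D)$ and $(\phi,\gamma)$, continuous in $t$ and $s$, with $\psi_l\in Y_a$, $\phi\in Y_{-a}$ and $D(t_0)=0$. Pairing the systems gives
$$\sum_kD_{lk}(t)\beta_k-\langle\psi_l(t),f\rangle-\bar\gamma_l=\langle(u(t)-u(s))\psi_l(t),\phi\rangle .$$
The right side is differentiable at $t=s$, with derivative given by (2.3).

Taking $f=0$ gives $|\dot D|\le C|D|$. So $D\equiv0$, and the $\psi_l(t)$ form a basis of the kernel. Taking $\beta=0$ then gives
$$\partial_t\psi_l=B\psi_l-\sum_k\langle B\psi_l,h_k\rangle\psi_k .$$
A change of basis, obtained from a linear ODE, removes the sum. Concatenating these local bases proves the lemma. ∎

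## 3. Gram solutions

Take integers $p_1<q_1\le p_2<q_2\le\dots\le p_m<q_m\le N$, and call the sets $[p_i,q_i)$ *blocks*. Let $A$ be a complex matrix with $m$ rows, whose $i$-th row is supported in $p_i\le j\le q_i$ and satisfies $A_{ip_i}A_{iq_i}\ne0$. Put
$$e_j=e^{\kappa_jx-\mathrm ijy-4\kappa_j^3t},\qquad f_i=\sum_{j<N}A_{ij}e_j,$$
$$\Theta=\det\Big(A_{iN}\overline{A_{kN}}+\int_{-\infty}^xf_i\bar f_k\Big)_{i,k\le m},\qquad w=2\partial_x^2\log\Theta.\tag{3.1}$$
We call $w$ a *Gram solution* and $w(0)$ a *Gram potential*. This class is invariant under translations in $t$, $x$ and $y$.

We use the classical Grammian formula [2, 10]. It states that if the $f_i$ are sums of exponentials that decay at $x=-\infty$ and solve $\mathrm if_y+f_{xx}=0$ and $f_t+4f_{xxx}=0$, then $\Theta=\det(C_{ik}+\int_{-\infty}^xf_i\bar f_k)$ solves Hirota's equation $(D_xD_t+D_x^4-3D_y^2)\Theta\cdot\Theta=0$ for any constants $C_{ik}$. Applied to $e^{\mathrm izy}f_i$, it shows that $w$ satisfies (1.1) with $v=2\partial_x\partial_y\log\Theta$.

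**Lemma 3.1.** *A Gram solution $w$ is a smooth solution. The functions $w,v$ and their derivatives decay exponentially in $x$, locally uniformly in $t$. There are finite nonempty sets $\mathcal C^\pm(w)$ and nonzero traveling wave solutions $w^{\pm,c}(x-ct,y)$ such that*
$$\Big\|w(t)-\sum_{c\in\mathcal C^\pm}w^{\pm,c}(\cdot-ct)\Big\|_E\to0\qquad(t\to\pm\infty).$$
*Moreover:*

1. *$|\mathcal C^-|=m$.*
2. *If $m=1$ and $A$ has support $n_0<\dots<n_k$, the incoming wave is a translate of $Z_{n_0n_k}$. The outgoing waves are translates of $Z_{n_0n_1},\dots,Z_{n_{k-1}n_k}$.*
3. *If $|\mathcal C^-|=|\mathcal C^+|=1$, then $w(0)$ is a translate of some $Z_{pq}$.*

*Proof.* Let $\Gamma_{jl}=1/(\kappa_j+\kappa_l)$ for $j,l<N$, let $\Gamma_{NN}=1$, and let $\Gamma_{jN}=\Gamma_{Nj}=0$ for $j<N$. This matrix is positive definite, and so is the matrix of its $m\times m$ minors $\Gamma_{II'}$. By the Cauchy–Binet formula,
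$$\Theta=\sum_{I,I'}A_Ie_I\,\Gamma_{II'}\,\overline{A_{I'}e_{I'}}\asymp\sum_{A_I\ne0}e^{2\ell_I},\qquad \ell_I=\sum_{j\in I}(\kappa_jx-4\kappa_j^3t).\tag{3.2}$$
Here the $A_I$ are the maximal minors of $A$, and $e_I=\prod_{j\in I}e_j$.

Let $g(x,t)$ be the gap between the two largest of the distinct linear forms $\ell_I$ that occur. Factoring out the largest exponential shows that every derivative of $\partial_x\log\Theta$ of positive order is $O(e^{-g})$. The largest and smallest $x$-slopes are attained only by $I=\{p_i\}$ and $I=\{q_i\}$. This gives the decay, and the conservation laws follow.

The gap $g$ is piecewise linear and homogeneous. In $\pm t>0$ it vanishes on finitely many rays $x=ct$, which define $\mathcal C^\pm$, and $g\gtrsim\min_{c}|x-ct|$. Along such a ray, $w(t,x+ct,y)$ converges locally smoothly to $2\partial_x^2\log\Theta_c$, where $\Theta_c$ keeps only the dominant $I,I'$ in (3.2). The same holds for $v$. The limit is an exponentially decaying traveling wave. It is nonzero because $\log\Theta_c$ has different slopes at $x=\pm\infty$. This proves the asymptotic formula.

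It remains to identify the dominant sets. Put
$$P_c(j)=c\kappa_j-4\kappa_j^3 .\tag{3.3}$$
This is strictly concave in $\kappa_j\ge0$, and $P_c(p)-P_c(q)=(\kappa_p-\kappa_q)(c-c_{pq})$. Every $I$ with $A_I\ne0$ selects one index from the support of each row.

For $t<0$ the dominant $I$ minimizes $\sum_I P_c(j)$. Row $i$ prefers $p_i$ if $c<c_{p_iq_i}$ and $q_i$ if $c>c_{p_iq_i}$. These speeds decrease strictly with $i$. So the preferred set has the form $\{p_1,\dots,p_k,q_{k+1},\dots,q_m\}$, and its minor is a nonzero product of endpoint entries. Hence $\mathcal C^-=\{c_{p_iq_i}\}$, which proves 1.

Let $m=1$. For $t<0$ the only tie is between the two endpoints. For $t>0$ we maximize $P_c$. Each $j$ in the support is the unique maximizer at $c=12\kappa_j^2$, and ties occur only between consecutive elements of the support. A row with two nonzero entries gives a translate of $Z_{pq}$. This proves 2, and 3 follows from 1 and 2. ∎

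If $u$ is a solution and $U=\sum w^i$ is a finite sum of Gram solutions, then
$$\frac{d}{dt}\|u-U\|_2^2\le6\|U_x\|_\infty\|u-U\|_2^2+12\Big\|\sum_{i\ne k}w^iw^k_x\Big\|_2\|u-U\|_2 .\tag{3.4}$$
This is the usual difference estimate. To justify it, expand the square, use conservation of $\|u\|_2$, and test (1.1) against $U$. In particular, a Gram solution is the only solution with its initial value.

## 4. Proof of Theorem 2

### 4.1. Eigenfunctions at infinity

**Lemma 4.1.** *Let $u\in E$ and $0\ne\psi\in K_j(u)$. There are $p\le j<q\le N$ such that $\mathcal A=\{a>0:\psi\in Y_a\}$ is an interval with endpoints $\kappa_q$ and $\kappa_p$. For small $\eta>0$ there are numbers $\gamma_s\neq0$ and a sequence $(r_s)\in\ell^2$ such that*
$$\big\|\operatorname{sech}(\eta(x-s))\,\big(\gamma_s^{-1}e^{\kappa_px+\mathrm ipy}\psi-1\big)\big\|_W\le Cr_s\tag{4.1}$$
*for all large positive integers $s$. If $q<N$, the same holds for large negative $s$ with $q$ in place of $p$.*

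*Proof.* The set $\mathcal A$ is an interval containing $a_j$. We first show that it is bounded. For $a=a_l$ with $l<0$, the symbol (2.2) has modulus at least $|k+l+\frac12+\xi^2+\mathrm i\xi|$. By Hausdorff–Young,
$$\|e^{a_lx}f\|_4\le C_0\|e^{a_lx}(H_0-z)f\|_2\qquad(f\in X_{a_l}),$$
with $C_0$ independent of $l$. Suppose that $\mathcal A$ is unbounded, and let $R$ satisfy $C_0\|u\|_{L^4(\{x>R,\ \psi\ne0\})}\le\frac12$. Then for all $l<\min(j,0)$,
$$\|e^{a_l(x-R)}\psi\|_4\le2C_0\|e^{a_j(x-R)}u\psi\|_2 .$$
Letting $l\to-\infty$ gives $\psi=0$ for $x>R$. Since $u\in L^4$, finitely many repetitions give $\psi=0$, a contradiction.

Let $\alpha=\sup\mathcal A$. Take $\eta<\alpha$ so small that $[\alpha-\eta,\alpha+\eta]$ contains no $\kappa_l$ other than possibly $\alpha$. Let $d_k$ be the $Y$ norm of $e^{\alpha x}\psi$ cut off smoothly to a neighborhood of $S_k$. Put
$$h_s=\|\operatorname{sech}(\eta(x-s))e^{\alpha x}\psi\|_Y<\infty,\qquad\text{so that}\qquad h_s^2\asymp\sum_ke^{-2\eta|k-s|}d_k^2 .$$
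Lemma 2.1, with $a,a'=\alpha\mp\eta$ and translated by $s$, gives $\gamma_s$ with
$$\|\operatorname{sech}(\eta(x-s))(e^{\alpha x}\psi-\gamma_se^{-\mathrm ipy})\|_Y\le Cr_sh_s,\qquad r_s^2:=h_s^{-2}\sum_ke^{-2\eta|k-s|}[u]_k^2d_k^2 .$$
The term with $\gamma_s$ is absent unless $\alpha=\kappa_p$ for some $p$.

Since $\alpha+\eta\notin\mathcal A$, we have $e^{\eta s}h_s\to\infty$ as $s\to\infty$. So each fixed $k$ contributes $o(1)$ to $r_s^2$, and (2.1) gives $r_s\to0$. It follows that $\alpha=\kappa_p$ for some $p$, that $|\gamma_s|\asymp h_s$, and that $\gamma_{s+1}/\gamma_s\to1$. Hence $d_k\le Ch_k\le Ce^{\eta|k-s|/2}h_s$ for $k,s\ge0$, and
$$r_s^2\le C\sum_{k\ge0}e^{-\eta|k-s|}[u]_k^2+Ce^{-\eta s}.$$
This is summable over $s\geq 0$ by (2.1).

If $\inf\mathcal A=0$, put $q=N$. Otherwise repeat the argument with $\alpha=\inf\mathcal A$ and $s\to-\infty$. ∎

Thus $\psi\in K_l(u)$ exactly when $l\in[p,q)$.

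### 4.2. Removing an eigenfunction

With $\psi,p,q$ as in Lemma 4.1, put
$$\tau=\int_x^\infty|\psi|^2,\qquad\rho=\frac{|\psi|^2}{\tau},\qquad\varphi=\frac\psi\tau,\qquad\chi=\frac{\psi}{\sqrt\tau},\qquad\tilde u=u-2\rho_x .$$
By (4.1), $\tau>0$ everywhere, so $\tau,\rho,\varphi,\chi\in W_{\rm loc}$. Integrating (4.1) and using $\eta<\kappa_p$, we find that on $S_s$, for large $s$,
$$\chi=\sqrt{2\kappa_p}\,\frac{\gamma_s}{|\gamma_s|}e^{-\mathrm ipy}+O_W(r_s),\qquad\rho=2\kappa_p+O_W(r_s).\tag{4.2}$$
If $q<N$, the same holds at $-\infty$ with $q$ in place of $p$. In that case $\rho$ is bounded and $\rho_x,\rho_{xx},\rho_y\in L^2$, so $\tilde u\in E$.

Two solutions of $H_u\psi=z\psi$ satisfy $(\phi\bar\psi)_y=\mathrm i(\phi_x\bar\psi-\phi\bar\psi_x)_x$. Hence $\Omega=\int_x^\infty\phi\bar\psi$ satisfies $H_0\Omega=-2\phi\bar\psi_x$, and
$$\tau_x=-|\psi|^2,\qquad\tau_y=2\operatorname{Im}(\psi_x\bar\psi).\tag{4.3}$$
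Direct substitution now gives
$$H_{\tilde u}\varphi=z\varphi,\qquad H_{\tilde u}\tilde\phi=z\tilde\phi\quad\text{for }\tilde\phi:=\phi-\varphi\Omega,\tag{4.4}$$
$$\mathrm i\chi_y+\chi_{xx}+\big(u-z-\rho_x+\tfrac14\rho^2\big)\chi=0 .\tag{4.5}$$

**Lemma 4.2.** *If $\rho$ is bounded and $\tilde u\in E$, then $\phi\mapsto\tilde\phi$ maps $K_l(u)$ into $K_l(\tilde u)$ for every $l$. Its kernel is $K_l(u)\cap\mathbb C\psi$.*

*Proof.* For $x'>x$ and fixed $y$,
$$|\varphi(x)\psi(x')|^2=\rho(x)\rho(x')\tau(x')/\tau(x)\le C.$$
So the map is bounded on $L^2_a$ for every $a>0$. If $\tilde\phi=0$, then $\phi=c\psi$ with $c=\Omega/\tau$, and $c_x=-\bar\psi\tilde\phi/\tau=0$. The equation for $\phi$ then gives $c_y=0$. Conversely, $\tilde\psi=0$. ∎

**Lemma 4.3.** *$\|\tilde u\|_2^2\le\|u\|_2^2-\mu([p,q))$, with equality if $q<N$.*

*Proof.* Multiply (4.5) by $2\bar\chi_x$, take real parts and integrate in $y$. This gives
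$$F'(x)=\frac14\int_{\mathbb T}(\tilde u^2-u^2)\,dy,\qquad F:=\int_{\mathbb T}\Big(\operatorname{Re}(\mathrm i\chi_y\bar\chi)+|\chi_x|^2-z\rho+\frac{\rho^3}{12}\Big)dy .$$
Let $F_s=\int\zeta(x-s)F(x)\,dx$, where $0\le\zeta\in C_c^\infty(0,1)$ has integral one. By (4.2), as $s\to+\infty$,
$$F_s\to2\pi\Big(2\kappa_p(p-z)+\frac23\kappa_p^3\Big)=-\frac{8\pi}3\kappa_p^3 .$$
If $q<N$, the limit at $-\infty$ is $-\frac{8\pi}3\kappa_q^3$, and the identity follows.

Let $q=N$. By Fatou's lemma it suffices to find real $s_k\to-\infty$ with $\liminf F_{s_k}\ge0$. Eliminating $\chi_y$ by (4.5) gives
$$F=\int_{\mathbb T}\Big(2|\chi_x|^2-\frac12\rho_{xx}+\frac12(\rho^2)_x-u\rho-\frac16\rho^3\Big)dy .$$
So it suffices to find $s_k$ with $\rho(\cdot+s_k)\to0$ in $L^3_{\rm loc}$.

Put $\theta=(1+e^{s-x})^{-1}$, $g=\sqrt\theta\,\psi$, $M(s)=\|g\|_2^2$ and $D(s)=\int\theta'|\psi_x|^2$. Multiply $H_u\psi=z\psi$ by $2\theta\bar\psi_x+\theta'\bar\psi$, integrate and take real parts. We obtain
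$$2D=\frac12\int\theta'''|\psi|^2-\int u_x\theta|\psi|^2\le C(M+\|g\|_4^2).$$
The equation also gives $\|H_0g\|_2\le C(\|g\|_4+\sqrt M+\sqrt D)$.

The one-dimensional Strichartz estimate, with $y$ as time, gives $\|g\|_6\le C(\|g\|_2+\|H_0g\|_2)$. By interpolation, $\|g\|_4\le\epsilon\|H_0g\|_2+C_\epsilon\sqrt M$ for every $\epsilon>0$. Taking $\epsilon$ small yields
$$D+\|g\|_4^2\le CM\quad\text{uniformly in }s.\tag{4.6}$$

Since $\psi\in L^2_a$ for all small $a>0$, the monotone function $M(s)$ grows subexponentially as $s\to-\infty$. So there are $s_k\to-\infty$ with $M'(s_k)/M(s_k)\to0$. The functions $\psi_k=\psi(\cdot+s_k)/\sqrt{M(s_k)}$ then tend to zero in $L^2_{\rm loc}$. By (4.6) they are bounded in $X_{\rm loc}$, so they tend to zero in $L^6_{\rm loc}$.

Let $\tau_k=\int_x^\infty|\psi_k|^2$. For each fixed $x_0$ we have $|\theta-1_{x>s+x_0}|\le C\theta'$, and therefore $\int\tau_k(x_0,y)\,dy\to1$. By (4.3), $\partial_y\tau_k\to0$ in $L^1_{\rm loc}$. So for each $R$ there are $x_k\in[R,R+1]$ with $\min_y\tau_k(x_k,y)\to1/2\pi$. By monotonicity in $x$, $\tau_k\ge1/7$ on $\{x\le R\}$ for large $k$. Hence $\rho(\cdot+s_k)=|\psi_k|^2/\tau_k\to0$ in $L^3_{\rm loc}$. ∎

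### 4.3. The inequality

Let $J\subset J(u)$ be finite and nonempty. Choose any nonzero $\psi\in K_{\min J}(u)$, with interval $[p,q)$, and pass to $\tilde u$. If $J\subset[p,q)$, stop. Otherwise $q<N$, so $\tilde u\in E$, and $J\setminus[p,q)\subset J(\tilde u)$ by Lemma 4.2. Repeat with this smaller set.

The process yields potentials $u=u_0,u_1,\dots,u_m$ and intervals $[p_i,q_i)$ that cover $J$. By Lemma 4.3,
$$\|u\|_2^2\ge\|u_m\|_2^2+\sum_i\mu([p_i,q_i))\ge\mu(J).\tag{4.7}$$
This proves the inequality. Since $\mu(\{j\})\to\infty$ as $j\to-\infty$, the set $J(u)$ is finite.

### 4.4. The equality case

Let $u$ be extremal and run the process with $J=J(u)$. By (4.7), $u_m=0$ and the intervals partition $J$, with $q_i\le p_{i+1}$. Denote the functions at step $i$ by $\psi_i,\varphi_i,\rho_i,\tau_i$, and put $\sigma_i=1/\tau_i$. Then
$$\partial_x\sigma_i=|\varphi_i|^2=\rho_i\sigma_i,\qquad u=2\partial_x^2\log(\sigma_1\cdots\sigma_m).$$
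If $q_i<N$, then $\sigma_i=\int_{-\infty}^x|\varphi_i|^2$ by (4.2).

The function $\varphi_m$ solves $H_0\varphi_m=z\varphi_m$. It is square integrable near $-\infty$ and is $O(e^{(\kappa_{p_m}+o(1))x})$ at $+\infty$. So it is a combination of the $e_j$ (at $t=0$) with $p_m\le j<N$.

If $q_m=N$, then $\sigma_m=\gamma+\int_{-\infty}^x|\varphi_m|^2$, and $\gamma\ge0$ is independent of $y$ by (4.3). In fact $\gamma>0$, since otherwise $\psi_m=\varphi_m/\sigma_m\notin L^2_{a_{N-1}}$.

Thus every $\rho_i$ is bounded. Applying Lemma 4.2 $m$ times gives $\dim K_j(u)=1$ for $j\in J$. We also have
$$|\varphi_i|\le C\sigma_i^{1/2},\quad|\psi_i|\le C\sigma_i^{-1/2},\quad \frac{\log\sigma_i}{2x}\to\begin{cases}\kappa_{p_i},&x\to+\infty,\\ \kappa_{q_i},&x\to-\infty,\end{cases}\tag{4.8}$$
uniformly in $y$.

For $i<m$ let $\mathcal G_i$ be the class of $f\in W_{\rm loc}$ with $|f|\le C_\epsilon(e^{(\kappa_{p_i}+\epsilon)x}+e^{(\kappa_{q_i}-\epsilon)x})$ for all $\epsilon>0$. It contains $\varphi_i$. For $k>i$ and $f\in\mathcal G_i$ set
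$$T_kf=f+\varphi_k\Omega_f,\qquad\Omega_f=\int_{-\infty}^xf\bar\psi_k .$$
Since $\kappa_{q_k}<\kappa_{q_i}$ and $\kappa_{p_k}<\kappa_{p_i}$, (4.8) shows that $T_k$ preserves $\mathcal G_i$.

This is the map (4.4) with a different primitive. The boundary term $(f\bar\psi_k)_x-2f\partial_x\bar\psi_k$ in the formula for $\partial_y\Omega_f$ tends to zero at $-\infty$ in distributions. So $T_k$ sends solutions for the potential $u_{k-1}$ to solutions for $u_k$. Differentiation verifies that
$$\int_{-\infty}^x(T_kf)\bar\varphi_k=\sigma_k\Omega_f,\qquad\int_{-\infty}^xT_kf\,\overline{T_kg}=\int_{-\infty}^xf\bar g+\sigma_k\Omega_f\overline{\Omega_g}.$$
By a Schur complement, applying $T_k$ to a family and adjoining $\varphi_k$, with diagonal entry $\sigma_k$, multiplies its Gram determinant by $\sigma_k$.

By induction, $\sigma_1\cdots\sigma_m$ is the determinant (3.1) for the functions $f_i=T_m\cdots T_{i+1}\varphi_i$ and $f_m=\varphi_m$. Here $A_{mN}=\sqrt\gamma$ if $q_m=N$. The $f_i$ solve $H_0f=zf$, and their growth bounds allow only the $e_j$ with $p_i\le j\le q_i$.

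Finally, a positive definite determinant is at most the product of its diagonal entries. Comparing this bound with (4.8) at $\pm\infty$ shows that all $A_{ip_i}$ and $A_{iq_i}$ are nonzero. So $u$ is a Gram potential with blocks $[p_i,q_i)$. This holds for every choice of the $\psi_i$ in the process.

### 4.5. The waves $Z_{pq}$

Consider a Gram potential $w$ with one row and block $[p,q)$. The pair $(f_1,-\Theta)$ satisfies (4.3). So by the computation behind (4.4), $b=f_1/\Theta$ solves $H_wb=zb$. Since $|b|\le C\Theta^{-1/2}$, we have $b\in K_j(w)$ for all $j\in[p,q)$.

Also $\int_x^\infty|b|^2=1/\Theta$, so removing $b$ gives $\tilde w=0$. For $q<N$, Lemma 4.3 gives $\|Z_{pq}\|_2^2=\mu([p,q))$. For $q=N$ this follows by direct integration. So $Z_{pq}$ is extremal with $J(Z_{pq})=[p,q)$, and Theorem 2 is proved. ∎

We need one more fact. The wave $Z_{pq}$ corresponds to $f_1=\sqrt{\kappa_p}\,e_p+\sqrt{\kappa_q}\,e_q$, with $A_{1N}=2^{-1/2}$ if $q=N$. It is even in $x$, so $b^*(x,y)=b(-x,y)$ is an adjoint eigenfunction, lying in $X_{-a_j}$ for all $j\in[p,q)$. Multiplying out gives
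$$\operatorname{Re}(b\,\overline{b^*})=\frac{\kappa_p+\kappa_q}{2(\kappa_p-\kappa_q)^2}Z_{pq}.$$
Since $\int Z_{pq}=8\pi(\kappa_p-\kappa_q)$, it follows that
$$\langle b,b^*\rangle\ne0 .\tag{4.9}$$

## 5. Trapping near the extremals

From now on $Z=Z_{0n}$. By Theorem 2 and (4.9), $z$ is an isolated, algebraically simple eigenvalue of $H_Z$ on $L^2_{a_j}$ for each $j\in[0,n)$. Analytic perturbation theory [5] gives a ball $\mathcal U$ about $Z$ with the following property. For $u\in\mathcal U$, the operator $H_u$ has exactly one eigenvalue $\lambda_j(u)$ near $z$ on $L^2_{a_j}$. It is simple and real-analytic in $u$.

Let $u$ be a solution with $u(0)\in\mathcal U$, and write $\lambda_j=\lambda_j(u(0))$. Lemma 2.2 gives, for all $t$, nonzero $\psi_j(t)\in Y_{a_j}$ with
$$H_{u(t)}\psi_j=\lambda_j\psi_j,\qquad\partial_t\psi_j=B\psi_j .$$
Define the *position* $s_j(t)$ as the least integer $s$ that maximizes $\|e^{a_jx}\psi_j(t)\|_{L^4(S_s)}$.

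A *test sequence* consists of solutions $u_\nu$ with $u_\nu(0)\to Z$ in $E$, together with arbitrary times $t_\nu$. We often omit the index $\nu$ from $\lambda_j,\psi_j,s_j$. A *decomposition* of a test sequence is a representation
$$u_\nu(t_\nu)=\sum_iw^i(\cdot-x_\nu^i)+o(1)\quad\text{in }L^2,$$
with finitely many nonzero *profiles* $w^i$, and centers satisfying $|x^i_\nu-x^k_\nu|\to\infty$ for $i\ne k$.

**Lemma 5.1.** *Every test sequence has a subsequence with a decomposition. In any decomposition the profiles are extremal, the sets $J(w^i)$ partition $[0,n)$, and $s_j(t_\nu)-x^i_\nu$ is bounded for $j\in J(w^i)$.*

*Proof.* The sequence $u_\nu(t_\nu)$ is bounded in $E$. Let $g_\nu$ be $e^{a_jx}\psi_j(t_\nu)$, normalized in $X$. Inverting the free operator and using (2.1),
$$1\le C\|u_\nu(t_\nu)g_\nu\|_2\le C\max_s\|g_\nu\|_{L^4(S_s)} .$$
By local compactness, every weak limit of $g_\nu(\cdot+s_j)$ is nonzero. So every weak limit $w$ of $u_\nu(t_\nu,\cdot+s_j)$ has $j\in J(w)$.

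Pass to a subsequence on which each difference $s_j-s_k$ is constant or diverges. Group the indices accordingly. For each group choose one of its positions as a center $x^i_\nu$, and take a weak limit $w^i$ there. The sets $J(w^i)$ cover $[0,n)$. By conservation of mass and Theorem 2,
$$\mu([0,n))=\lim\|u_\nu(t_\nu)\|_2^2\ge\sum_i\|w^i\|_2^2\ge\sum_i\mu(J(w^i))\ge\mu([0,n)).$$
So equality holds throughout, which gives a decomposition with the stated properties.

In any decomposition, the only nonzero weak limits of translates of $u_\nu(t_\nu)$ are translates of the profiles. So along subsequences any other decomposition agrees with this one, up to relabeling and bounded shifts. ∎

Write $w^i(t)$ for the Gram solution with initial value $w^i$.

**Lemma 5.2.** *Consider a test sequence with a decomposition.*

1. *If $t'_\nu\to t\in\mathbb R$, then $u_\nu(t_\nu+t'_\nu)$ has a decomposition with profiles $w^i(t)$ and the same centers. Also $J(w^i(t))=J(w^i)$.*
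2. *If $T_\nu\to\infty$ slowly enough, then $u_\nu(t_\nu\pm T_\nu)$ has a decomposition with centers $x^i_\nu\pm cT_\nu$, $c\in\mathcal C^\pm(w^i)$. Each profile is a translate of some $Z_{pq}$ with $c_{pq}=c$.*
3. *The remainder in the decomposition tends to zero in $E$.*

*Proof.* By (3.4) and Gronwall's inequality,
$$u_\nu(t_\nu+t)-\sum_i w^i(t,\cdot-x^i_\nu)\to0\quad\text{in }L^2,$$
locally uniformly in $t$. With Lemma 2.2 this proves 1.

Lemma 3.1 and a diagonal argument give the decomposition in 2. Its profiles are traveling waves, and they are extremal by Lemma 5.1. By Theorem 2 and uniqueness, each is a Gram solution with $\mathcal C^+=\mathcal C^-=\{c\}$. Lemma 3.1(3) completes the proof of 2.

The outgoing profiles in 2 are therefore translates of the waves $Z_{n_{k-1}n_k}$, for some $0=n_0<\dots<n_m=n$. Apply conservation of energy to the $w^i$, and to a one-row Gram solution with support $\{n_k\}$. This gives
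$$\sum_i\mathcal E(w^i)=\sum_k\mathcal E(Z_{n_{k-1}n_k})=\mathcal E(Z)=\lim\mathcal E(u_\nu).$$
The remainder $r_\nu$ tends to zero in $L^3$. It also tends to zero weakly in $E$ after any translations. Hence
$$\mathcal E(u_\nu)=\sum_i\mathcal E(w^i)+\|\partial_xr_\nu\|_2^2+3\|\partial_x^{-1}\partial_yr_\nu\|_2^2+o(1),$$
which proves 3. ∎

Theorem 1(c) follows by contradiction from Lemmas 5.1 and 5.2(3). For $n=1$, note that a Gram potential whose only block is $\{0\}$ is a translate of $Z_{01}$.

## 6. Proof of Theorem 1(a)

Put $D_j=s_{j-1}-s_j$ for $1\le j<n$.

**Lemma 6.1.** *There are $\delta_0,R_0>0$ such that, if $\|u(0)-Z\|_E<\delta_0$, then for each $j$ either $D_j(t)\to+\infty$ as $t\to\infty$, or $|D_j(t)|\le R_0$ for all large $t$.*

*Proof.* There is $C$ such that, for $\delta_0$ small,
$$|s_j(t+t')-s_j(t)|\le C\qquad(t\in\mathbb R,\ |t'|\le1).\tag{6.1}$$
Otherwise some test sequence would contradict Lemmas 5.1 and 5.2(1).

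We claim that, for $R$ large and $\delta_0$ small,
$$|D_j(t)|\ge R\quad\Longrightarrow\quad D_j(t+T)\ge D_j(t)+1\ \text{ for some }T\in[1,R].\tag{6.2}$$
If not, take a test sequence that violates (6.2) with $R=\nu$, and pass to a decomposition. Let $T_\nu\le\nu$ tend to infinity slowly.

By (6.1), $|D_j(t_\nu+T_\nu)|\to\infty$. So $j-1$ and $j$ belong to different profiles in Lemma 5.2(2). These profiles must be translates of $Z_{pj}$ and $Z_{jq}$, with $p<j<q$. Lemma 5.1, at the times $t_\nu$ and $t_\nu+T_\nu$, gives
$$D_j(t_\nu+T_\nu)-D_j(t_\nu)=(c_{pj}-c_{jq})T_\nu+O(1)\to+\infty .$$
Here (6.1) ensures that each index stays with a wave emitted by its original profile, because $T_\nu$ is much smaller than the distances between the centers. This contradiction proves (6.2).

If $D_j(t)\ge R$ at some time, then (6.1) and iteration of (6.2) give $D_j\to+\infty$. Otherwise $D_j<R$ at all times. In that case advance time by the step in (6.2) whenever $D_j\le-R$, and by $1$ otherwise. After finitely many steps $D_j>-R$. By (6.1), from then on $D_j$ is bounded below by a constant depending only on $C$ and $R$. ∎

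The *partition* of $u$ is $0=n_0<\dots<n_m=n$, where $n_1,\dots,n_{m-1}$ are the indices with $D_j\to+\infty$.

Suppose that $u_\nu(0)\to Z$ and that all $u_\nu$ have the same partition. Choose $t^*_\nu$ so that, for $t\ge t_\nu^*-\nu$, we have $D_j\ge\nu$ at the interior partition points and $|D_j|\le R_0$ at the other indices. Call a test sequence *late* if $t_\nu\ge t_\nu^*$.

**Lemma 6.2.** *The profiles in any decomposition of a late sequence are translates of the waves $Z_{n_{i-1}n_i}$.*

*Proof.* Let $T_\nu\le\nu$ tend to infinity slowly. By Lemma 5.1, at each of the times $t_\nu$ and $t_\nu\pm T_\nu$ there are exactly $m$ profiles, with index sets $[n_{i-1},n_i)$. By Lemma 5.2(2), $|\mathcal C^\pm(w^i)|=1$ for every $i$. Now apply Lemma 3.1(3). ∎

Fix $\varepsilon>0$, and write $\hat s_i=s_{n_{i-1}}$. There is $\delta>0$ such that every solution with $\|u(0)-Z\|_E<\delta$ has the following two properties at every sufficiently large $t$:

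- (1.2) holds for some $x_i,y_i$ with $|x_i-\hat s_i(t)|\le1/\delta$.
- For some $T\in[1,1/\delta]$ and all $i$, $|\hat s_i(t+T)-\hat s_i(t)-c_{n_{i-1}n_i}T|\le\varepsilon T$.

Indeed, failure for every $\delta=1/\nu$ would give a late sequence contradicting Lemmas 5.1, 5.2 and 6.2. Iterating the second property and using (6.1) gives the bound on $x_i(t)/t$. This proves (a). ∎

## 7. Proof of Theorem 1(b)

Define
$$\Delta=\prod_{j=1}^{n-1}(\lambda_{j-1}-\lambda_j)\quad\text{on }\mathcal U .$$
We show that $\lambda_{j-1}\ne\lambda_j$ forces a break at $j$, and then that $\Delta\not\equiv0$.

**Proposition 7.1.** *If $\|u(0)-Z\|_E$ is small enough and $\lambda_{j-1}\ne\lambda_j$, then $j$ belongs to the partition of $u$.*

*Proof.* Suppose not. Then there are solutions with $u_\nu(0)\to Z$ and a common partition, such that $\lambda_{j-1}\ne\lambda_j$ and $j$ lies strictly between consecutive partition points $p<q$.

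Let $\omega=(e^{-a_{j-1}x}+e^{-a_jx})^{-1}$. The space $X_\omega$ contains both $X_{a_{j-1}}$ and $X_{a_j}$. Let $\theta_\nu(t)$ be the sine of the angle between the complex lines through $\psi_{j-1}(t)$ and $\psi_j(t)$, in the norm $\|\omega(\cdot-s_j(t))f\|_2$. It is positive because the eigenvalues differ. Choose $t_\nu\ge t_\nu^*$ with
$$\theta_\nu(t_\nu)\le\max\Big(2\inf_{t\ge t^*_\nu}\theta_\nu(t),\ |\lambda_j-\lambda_{j-1}|\Big).\tag{7.1}$$
We will show that the angle later drops below this infimum.

Pass to a decomposition and use Lemma 6.2. After translating in $t,x,y$, we may assume that $t_\nu=0$, and that the profile with index set $[p,q)$ is $Z_{pq}$, centered at the origin. Let $b$ be its bound state, and put
$$c=c_{pq},\qquad Q(t)=Z_{pq}(\cdot-ct),\qquad L_\nu(t)=H_{u_\nu(t)}-z .$$

**Step 1: compactness.** *Let $\varpi$ be one of the weights $\omega$, $e^{a_{j-1}x}$, $e^{a_jx}$, and let $t'_\nu\to t$. Suppose that $f_\nu\in X_\varpi$ is bounded in $L^2_\varpi$, and that $L_\nu(t'_\nu)f_\nu\to g$ in $L^2_\varpi$. Then a subsequence converges in $X_\varpi$ to a solution of $(H_{Q(t)}-z)f=g$.*

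Lemma 2.1 (or invertibility of the free operator, for a pure exponential weight) and the inequality $\|h\|_4\le\epsilon\|h\|_X+C_\epsilon\|h\|_2$ bound $f_\nu$ in $X_\varpi$. A weak limit $f$ solves the limit equation, and $L_\nu(t_\nu')f\to g$ strongly. Subtracting $f$, we may assume that $f=g=0$.

By the free estimate again, it suffices to show that $u_\nu(t'_\nu)f_\nu\to0$ in $L^2_\varpi$. Insert the decomposition of $u_\nu(t'_\nu)$. The remainder is negligible by Lemma 5.2(3). The term $Q(t)f_\nu$ tends to zero because multiplication by $Q(t)$ is compact.

At any other center, $\varpi(x+x^i_\nu)/\varpi(x^i_\nu)\to e^{a_lx}$ along a subsequence, with $l\in\{j-1,j\}$. So the weak limits of $\varpi(x^i_\nu)f_\nu(\cdot+x^i_\nu)$ lie in $K_l(w^i(t))$. This space is zero, because $l\in[p,q)$. So these terms also tend to zero, by compactness of multiplication by $w^i(t)$. This proves Step 1.

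In particular, for fixed $t$ and $l\in\{j-1,j\}$, the normalized $\psi_l(t)$ approach the line $\mathbb Cb(\cdot-ct)$ in $X_{a_l}$. So $\limsup_\nu|s_j(t)-ct|$ is bounded by a constant depending only on $b$.

Let $\vartheta_\nu(t)$ be the sine of the same angle, measured with the weight $\omega(\cdot-ct)$. Then $\vartheta_\nu(0)\to0$. Also, for each $t$ and all large $\nu$,
$$C_1^{-1}\le\vartheta_\nu(t)/\theta_\nu(t)\le C_1,\tag{7.2}$$
with $C_1$ independent of $t$.

**Step 2: a second limit solution.** Normalize $\psi_{j-1}(0)$ and $\psi_j(0)$ in $L^2_\omega$, and write
$$\psi_j(t)=\alpha_\nu\psi_{j-1}(t)+\vartheta_\nu(0)\,\eta_\nu(t),$$
where $\alpha_\nu$ is constant and $\eta_\nu(0)$ is a unit vector orthogonal to $\psi_{j-1}(0)$. Then $|\alpha_\nu|\to1$, $\partial_t\eta_\nu=B\eta_\nu$, and
$$(H_{u_\nu(t)}-\lambda_j)\eta_\nu=r_\nu\psi_{j-1},\qquad r_\nu=\frac{\alpha_\nu(\lambda_j-\lambda_{j-1})}{\vartheta_\nu(0)} .$$

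We claim that $r_\nu\to0$. Otherwise Step 1, applied to a subsequence of $\eta_\nu(0)/r_\nu$, gives a solution $f\in X_\omega$ of $(H_{Z_{pq}}-z)f=b$. Pairing with $b^*\in X_{1/\omega}$ contradicts (4.9).

So $|\lambda_j-\lambda_{j-1}|=o(\theta_\nu(0))$. For large $\nu$, (7.1) therefore gives
$$\theta_\nu(t)\ge\tfrac12\theta_\nu(0)\quad\text{for all }t\ge0 .\tag{7.3}$$

**Step 3: the limit on $[0,T]$.** Fix $T>0$. There are finitely many test functions $h_k$ such that, for large $\nu$, all $t\in[0,T]$ and all $f\in X_\omega$,
$$\|f\|_{L^2_\omega}\le C\Big(\|L_\nu(t)f\|_{L^2_\omega}+\sum_k|\langle f,h_k\rangle|\Big).$$
Otherwise Step 1 would give a nonzero limit orthogonal to a dense sequence of test functions.

Apply this to $\psi_{j-1}$ and $\eta_\nu$ together. The terms with $L_\nu$ can be absorbed, because $\lambda_{j-1},\lambda_j\to z$ and $r_\nu\to0$. For both functions and every test function $h$,
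$$|\partial_t\langle f,h\rangle|=|\langle f,Bh\rangle|\le C_h\|f\|_{L^2_\omega}.$$
By Gronwall's inequality both functions are bounded in $L^2_\omega$ on $[0,T]$, and they are equicontinuous in distributions.

By Arzelà–Ascoli and Step 1, a subsequence converges in $X_\omega$, for each $t$, to limits $\psi(t)$ and $\eta(t)$. By Lemma 5.2, both limits solve
$$H_{Q(t)}f=zf,\qquad f_t=B_Qf,\tag{7.4}$$
where $B_Q$ is the operator $B$ for the solution $Q$. The vectors $\psi(0)\in\mathbb Cb$ and $\eta(0)$ are orthonormal in $L^2_\omega$.

**Step 4: the rates.** We have $|Z_{pq}|\le Ce^{-(\kappa_p-\kappa_q)|x|}$ and $a_{j-1}-a_j<\kappa_p-\kappa_q$. So any solution $f\in X_\omega$ of $H_Qf=zf$ has $Qf\in L^2_{a_{j-1}}$. Inverting the free operator in this weight and using Lemma 2.1 gives
$$f=\ell\,e^{-\kappa_jx-\mathrm ijy}+g,\qquad \ell\in\mathbb C,\quad g\in X_{a_{j-1}} .$$
Since $K_{j-1}(Z_{pq})=\mathbb Cb$, the coefficient $\ell$ determines $f$ modulo the bound state.

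Test the second equation in (7.4) against $\zeta(x-s)e^{\kappa_jx-\mathrm ijy}$, with $\zeta$ as in Lemma 4.3, and let $s\to+\infty$. The contributions of $g$ and $Q$ vanish in the limit, and we obtain $\ell(t)=e^{4\kappa_j^3t}\ell(0)$.

In particular, $\psi(t)=\beta(t)b(\cdot-ct)$ for some scalar $\beta(t)$. At $+\infty$, $b$ is asymptotic to a nonzero multiple of $e^{-\kappa_px-\mathrm ipy}$. The same argument gives $\beta(t)e^{\kappa_pct}=e^{4\kappa_p^3t}\beta(0)$.

So, in the norm with weight $\omega(\cdot-cT)$ and with $P_c$ from (3.3),
$$\|\psi(T)\|=e^{-P_c(p)T},\qquad\operatorname{dist}(\eta(T),\mathbb C\psi(T))=e^{-P_c(j)T}.$$
Therefore
$$\frac{\vartheta_\nu(T)}{\vartheta_\nu(0)}=\frac{\operatorname{dist}(\eta_\nu(T),\mathbb C\psi_{j-1}(T))}{\|\alpha_\nu\psi_{j-1}(T)+\vartheta_\nu(0)\eta_\nu(T)\|}\longrightarrow e^{-(P_c(j)-P_c(p))T}.$$
Since $P_c(p)=P_c(q)$ and $p<j<q$, strict concavity gives $P_c(j)>P_c(p)$. For large $T$ this contradicts (7.2) and (7.3). ∎

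**Proposition 7.2.** *For $1\le j<n$, the function $\lambda_{j-1}-\lambda_j$ is not identically zero on $\mathcal U$.*

*Proof.* Let $w(t)$ be a one-row Gram solution with support $\{0,1,\dots,n\}$. By Lemma 3.1(2), we may translate it in $t,x,y$ so that $w_0=w(0)\in\mathcal U$. By §4.5, its bound state $b$ lies in $K_l(w_0)$ for every $l\in[0,n)$. So $\lambda_l(w_0)=z$.

Let $\phi_l\in X_{-a_l}$ be the adjoint eigenfunction with $\langle b,\phi_l\rangle=1$. The derivative of $\lambda_l$ at $w_0$ is $h\mapsto\langle hb,\phi_l\rangle$. Suppose that $\lambda_{j-1}\equiv\lambda_j$. Since $E$ is dense in real $L^2$ and $b\neq0$ almost everywhere, it follows that $\phi_{j-1}=\phi_j$.

Let $\check f(x,y)=f(-x,y)$. Then $\check\phi_l\in K_l(\check w_0)$ for all $l\in[0,n)$, and $\|\check w_0\|_2^2=\mu([0,n))$. So $\check w_0$ is extremal. Its solution is $w(-t,-x,y)$, which has $n$ incoming waves. By Lemma 3.1(1), every run of the process in §§4.3–4.4 on $\check w_0$ must produce $n$ blocks, all of them singletons.

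However, $\check\phi_j$ lies in $K_{j-1}(\check w_0)\cap K_j(\check w_0)$. The first $j-1$ steps remove the blocks $\{0\},\dots,\{j-2\}$. By Lemma 4.2, the image of $\check\phi_j$ after these steps is still a nonzero element of $K_{j-1}\cap K_j$. Choosing it at the next step gives a block containing both $j-1$ and $j$, a contradiction. ∎

The ball $\mathcal U$ is connected, so the product $\Delta$ of these nonzero analytic functions is not identically zero. If $\Delta(u(0))\ne0$, Proposition 7.1 shows that the partition of $u$ is $0<1<\dots<n$. This completes the proof of Theorem 1. ∎
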